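\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\kk}{\Bbbk}
\newcommand{\KV}{K_0(\mathrm{Var})}
\newcommand{\Kb}{\overline K}
\newcommand{\RC}{C(\mathrm{Var})}
\newcommand{\PS}{\mathsf{P\Lambda}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\tX}{\widetilde X}
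\newcommand{\reg}{\mathrm{reg}}
\newcommand{\defn}[1]{\textsf{#1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\NE}{NE}
\renewcommand{\arraystretch}{1.15}

\title[Motivic zeta functions of surfaces]{Quantum cohomology and the motivic\\ zeta functions of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use quantum cohomology to prove that the motivic zeta function of a complex surface is rational after inverting the class of the affine line if and only if the surface is ruled. We also map the Grothendieck ring of varieties onto the $\lambda$-ring of polysymmetric functions, and show that motivic zeta functions need not be rational over the ring of characteristic cycles.
\end{abstract}

\maketitle

\section{Introduction}

The Grothendieck ring of varieties is known mainly through its maps to simpler rings. The classical ones come from point counts and cohomology, and a second family comes from stable birational geometry \cite{LL03}. A third source of invariants has recently appeared in enumerative geometry. Iritani \cite{Iri} determined how quantum cohomology changes under a blowup, and Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} turned his theorem into obstructions to the rationality of varieties. Here we bring this source to bear on symmetric products.

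We work over $\CC$. Let $\LL\in\KV$ be the class of the affine line, and let
\[
Z_X(t)=\sum_{n\geq0}[\Sym^nX]\,t^n\in\KV[\![t]\!]
\]
be the \defn{motivic zeta function} of a quasi-projective variety $X$. A series $f\in R[\![t]\!]$ is \defn{rational} if $gf\in R[t]$ for some $g\in1+tR[t]$. Kapranov \cite{Kap} proved that $Z_X$ is rational for curves and asked whether it always is. Larsen and Lunts \cite{LL03,LL04} showed that for a surface it is rational only if the surface is ruled, that is, birational to $C\times\PP^1$ for a curve $C$.

Two ways of restoring rationality have been proposed. One is to invert $\LL$. The other is to impose on symmetric products the identities satisfied by symmetric functions. We show that the first does not help for a single surface, and that the second fails as well.

\subsection{Inverting the affine line}

Denef and Loeser \cite[Conj.~7.5.1]{DL} conjectured that $Z_X$ is always rational over $\KV[\LL^{-1}]$, the ring in which motivic integration takes place. Birational invariants say nothing about this, because they send $\LL$ to zero. Larsen and Lunts \cite{LL20} later used Galois representations to give a counterexample over $\QQ$, a particular K3 surface. Shein \cite{Shein} extended the irrationality theorem of \cite{LL04} to higher dimensions, again modulo $\LL$, and asked when $Z_X$ is rational after localization. We answer this for all surfaces.

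\begin{theorem}\label{thm:criterion}
For a smooth connected projective surface $S$ the following are equivalent:
\begin{enumerate}
\item $S$ is ruled,
\item $Z_S$ is rational over $\KV$,
\item $Z_S$ is rational over $\KV[\LL^{-1}]$,
\item $Z_S$ is rational over $\KV/(\LL-1)$.
\end{enumerate}
\end{theorem}

The same criterion holds for singular and open surfaces, and there is one for ruled threefolds (Corollary~\ref{cor:others}). The theorem includes surfaces that Hodge theory cannot tell apart from rational ones. For instance, the zeta function of a fake projective plane has the same Hodge realization as that of $\PP^2$.

In fact a single generalized Euler characteristic detects every surface that is not ruled, and it shows much more than the absence of a linear recurrence.

\begin{theorem}\label{thm:independence}
There is a ring homomorphism $\xi\colon\KV\to\CC$ with $\xi(\LL)=1$ such that, for every smooth connected projective surface $S$ that is not ruled, the numbers
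\[
\xi(\Sym^2S),\ \xi(\Sym^4S),\ \xi(\Sym^6S),\ \ldots
\]
are algebraically independent over $\QQ$. If $b_1(S)>0$, then all of the $\xi(\Sym^nS)$ with $n\geq1$ are algebraically independent.
\end{theorem}

\subsection{The spectral class}

Let $\cP$ be the multiplicative monoid of nonzero Laurent polynomials in $y$ with coefficients in $\ZZ_{\geq0}$. We write $\{P\}$ for the basis element of the monoid ring $\ZZ[\cP]$ given by $P\in\cP$. For a smooth connected projective variety $Y$ put
\[
P_Y=\sum_ib_i(Y)\,y^i,\qquad \overline P_Y=y^{-\dim Y}P_Y.
\]
We call $Y$ \defn{minimal} if its canonical class is nef. The Poincar\'e polynomial is additive on $\KV$. The next theorem says that on minimal varieties it can be treated as an indivisible symbol.

\begin{theorem}\label{thm:spectral}
There is a homomorphism of groups $\spc\colon\KV/(\LL-1)\to\ZZ[\cP]$ such that $\spc(Y)=\{\overline P_Y\}$ for every minimal variety $Y$.
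\end{theorem}

\begin{figure}[H]
\[
\begin{array}{|l|l|l|}
\hline
S&P_S&\spc(S)\\
\hline
\PP^2&1+y^2+y^4&3\{1\}\\
\text{fake projective plane}&1+y^2+y^4&\{y^{-2}+1+y^2\}\\
\hline
\PP^2\text{ blown up at 8 points}&1+9y^2+y^4&11\{1\}\\
\text{Barlow surface}&1+9y^2+y^4&\{y^{-2}+9+y^2\}\\
\hline
\PP^2\text{ blown up at 9 points}&1+10y^2+y^4&12\{1\}\\
\text{Enriques surface}&1+10y^2+y^4&\{y^{-2}+10+y^2\}\\
\hline
\end{array}
\]
\caption{Spectral classes of surfaces with equal Hodge numbers.}
\end{figure}

Following Larsen and Lunts, we pass from symmetric products to Hilbert schemes of points. The Hilbert schemes of a minimal surface are minimal, and so are their products. Theorem~\ref{thm:spectral} therefore turns a polynomial relation among symmetric products into a multiplicative relation among Poincar\'e polynomials. G\"ottsche's formula rules these out.

\begin{remark}
The map $\spc$ is a numerical variant of the chemical formula of \cite{KKPY}. Splitting cohomology by the generic eigenvalues of the Euler field is their idea, and so is the observation that a minimal variety has only one eigenvalue. The link with Bittner's presentation of $\KV$ is noted in \cite{CKK}, and exponents of the quantum connection are studied in \cite{CKK,KS}. We construct the variant we need directly from Iritani's theorem.
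\end{remark}

\subsection{Characteristic cycles}

The rule $\sigma_t([X])=Z_X(t)$ makes $\KV$ a $\lambda$-ring which is not special. Larsen and Lunts \cite[Question~8.8]{LL04} asked whether $Z_X$ becomes rational over the largest special quotient. G and O'Desky \cite{GO} asked the same about a further quotient, the \defn{ring of characteristic cycles} $\RC$. It is the largest $\lambda$-quotient of $\KV$ that is a binomial ring. They also introduced the ring $\PS$ of polysymmetric functions, the free special $\lambda$-ring on generators $M_1,M_2,\ldots$. Both questions have a negative answer.

\begin{theorem}\label{thm:binomial}\,
\begin{enumerate}
\item For each $d\geq1$ let $\mathcal U_d\subset\PP^3$ be a smooth surface of degree $d+4$. There is a surjective $\lambda$-ring homomorphism $\KV\to\PS$ sending $[\mathcal U_d]$ to $M_d$ for all $d$.
\item Let $X$ be a simply connected smooth projective variety of positive dimension with ample canonical class. Then $Z_X$ is not rational over $\RC$.
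\end{enumerate}
\end{theorem}

By the first part, the only $\lambda$-ring identities among the classes $[\mathcal U_d]$ in the special quotient are those that hold in $\PS$. The proof of this theorem uses birational geometry and is independent of the others.

\begin{remark}
Two problems remain open here. We do not prove Theorem~\ref{thm:criterion} in higher dimensions, where symmetric products of minimal varieties have no crepant resolution. And the homomorphisms in Theorem~\ref{thm:binomial} kill $\LL$, so we do not decide what happens if both modifications of $\KV$ are made at once.
\end{remark}

\section{Spectra of formal connections}

Let $\kk$ be an algebraically closed field of characteristic zero.

\begin{definition}
A \defn{formal connection} over $\kk$ is a free $\kk[\![z]\!]$-module $H$ of finite rank with a $\kk$-linear map $\nabla\colon H\to z^{-1}H$ satisfying $\nabla(fh)=zf'h+f\nabla h$. Its \defn{eigenvalues} are those of the endomorphism $U$ of $H/zH$ induced by $-z\nabla$.
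\end{definition}

In a basis we have $\nabla=z\partial_z-z^{-1}U+O(1)$. Put $M=H[z^{-1}]$. For $c\in\kk$ and $\alpha\in\frac12\ZZ$ let
\[
M_c^\alpha=\bigcup_{N\geq1}\ker\big((\nabla+c/z-\alpha)^N\colon M\to M\big).
\]
Note that $zM_c^\alpha=M_c^{\alpha+1}$.

\begin{lemma}\label{lem:finite}
The space $M_c^\alpha$ is finite-dimensional over $\kk$, and it is zero unless $c$ is an eigenvalue. Its formation commutes with extensions of algebraically closed fields.
\end{lemma}

\begin{proof}
Put $D=\nabla+c/z-\alpha$. If $M_c^\alpha\neq0$, then $Dm=0$ for some $m\neq0$, and $U-c$ kills the leading coefficient of $m$.

Let $w_1,\ldots,w_r\in M_c^\alpha$ be linearly independent over $\kk$, with each $Dw_i$ in the $\kk$-span $W_i$ of $w_1,\ldots,w_{i-1}$. We claim that they are independent over $\kk(\!(z)\!)$, which bounds the dimension by the rank of $H$. If not, take the first $i$ such that $w_i=\sum_jz^jf_j$ with $f_j\in W_i$. The map $W_i(\!(z)\!)\to M$ is injective, so applying $D$ gives $(j+D)f_j=0$ for $j\neq0$. As $D$ is nilpotent on $W_i$, we get $w_i=f_0\in W_i$, a contradiction.

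Finally let $\kk'/\kk$ be an extension, and let $m'$ lie in the corresponding space over $\kk'$, with $c\in\kk$. Any $\kk$-linear map $\ell\colon\kk'\to\kk$, applied to the coefficients, commutes with $D$. Hence $\ell(m')\in M_c^\alpha$. Choose a basis $m_i$ of $M_c^\alpha$ and finite linear combinations $\lambda_i$ of coefficients with $\lambda_i(m_j)=\delta_{ij}$. Then $m'-\sum_i\lambda_i(m')m_i$ is killed by every $\ell$, so it is zero.
\end{proof}

The following is the usual spectrum of a lattice with respect to the $V$-filtration (cf.~\cite{Sab}), taken one eigenvalue at a time and restricted to half-integral exponents.

\begin{definition}
Let $V_c^\alpha\subset M$ be the $\kk[\![z]\!]$-module generated by $M_c^\alpha$ and $M_c^{\alpha+1/2}$. Let $F_c^\alpha$ be the image of $V_c^\alpha\cap H$ in $H/zH$. These form a decreasing filtration, and we put
\[
\nu_c=\sum_{\alpha\in\frac12\ZZ}\dim\big(F_c^\alpha/F_c^{\alpha+1/2}\big)\,y^{2\alpha}.
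\]
The \defn{spectral class} of $H$ is the finite sum
\[
\spc(H)=\sum_{c\,:\,\nu_c\neq0}\{\nu_c\}\in\ZZ[\cP].
\]
\end{definition}

\begin{lemma}\label{lem:formal}
The spectral class is unchanged by extensions of algebraically closed fields, and by replacing $\nabla$ with $\nabla-a/z$ for $a\in\kk$. If $H_1$ and $H_2$ have no eigenvalue in common, then $\spc(H_1\oplus H_2)=\spc(H_1)+\spc(H_2)$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:finite} and the flatness of $\kk'[\![z]\!]$ over $\kk[\![z]\!]$. Replacing $\nabla$ with $\nabla-a/z$ only translates the index $c$. For a direct sum, $\nu_c$ is the sum of the two polynomials, and at most one of them is nonzero.
\end{proof}

\begin{proposition}\label{prop:triangular}
Let $G=\bigoplus_{\alpha\in\frac12\ZZ}G_\alpha$ be a nonzero finite-dimensional graded vector space, and let $\mu$ act on $G_\alpha$ by $\alpha$. Let $U$ be an endomorphism with $U(G_\alpha)\subset\bigoplus_{\beta\geq\alpha+1}G_\beta$ for all $\alpha$. Then the connection $\nabla=z\partial_z-z^{-1}U+\mu$ on $G[\![z]\!]$ has spectral class $\{\sum_\alpha\dim(G_\alpha)\,y^{2\alpha}\}$.
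\end{proposition}

\begin{proof}
The only eigenvalue is $0$. Give $z^mG_\alpha$ the weight $m+\alpha$, and let $W^\alpha\subset G(\!(z)\!)$ consist of the series whose terms all have weight at least $\alpha$. By hypothesis $z^{-1}U$ does not lower weights. So $\nabla$ preserves $W^\alpha$, and it acts on $W^\alpha/W^{\alpha+1/2}$ as $\alpha$ plus a nilpotent operator.

Looking at the terms of lowest weight shows that $M_0^\alpha\subset W^\alpha$. Since the filtration is complete, $\nabla-\alpha$ is bijective on $W^{\alpha+1/2}$. Given $x\in W^\alpha$, we have $(\nabla-\alpha)^Nx\in W^{\alpha+1/2}$ for large $N$, so this element equals $(\nabla-\alpha)^Nx'$ for some $x'\in W^{\alpha+1/2}$. Then $x-x'\in M_0^\alpha$. Thus $M_0^\alpha$ surjects onto $W^\alpha/W^{\alpha+1/2}$.

As $zW^\alpha=W^{\alpha+1}$, Nakayama's lemma gives $V_0^\alpha=W^\alpha$. Hence $F_0^\alpha=\bigoplus_{\beta\geq\alpha}G_\beta$.
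\end{proof}

\section{The spectral class of a variety}

\subsection{The quantum connection}

Let $Y$ be a smooth connected projective variety of dimension $d$. Cohomology has complex coefficients, and $\mu_Y$ acts on $H^i(Y)$ by $(i-d)/2$. Let $\NE(Y)$ be the monoid of effective curve classes in $H_2(Y,\ZZ)$ modulo torsion.

Choose a homogeneous basis $\phi_j$ of $\bigoplus_{i\geq2}H^{2i}(Y)$ with dual coordinates $s_j$, and write $s=\sum_js_j\phi_j$. Introduce symbols $x^\beta$ for $\beta\in\NE(Y)$, and set
\[
\deg s_j=2-\deg\phi_j<0,\qquad \deg x^\beta=2c_1(Y)\cdot\beta.
\]
Let $R_Y$ be the ring of finite sums of homogeneous series $\sum_\beta f_\beta(s)x^\beta$ with $f_\beta\in\CC[s]$. Only finitely many $\beta$ have bounded degree with respect to an ample class, and comparing terms of lowest ample degree shows that $R_Y$ is a domain.

Put $E=c_1(Y)+\sum_j(1-\frac12\deg\phi_j)s_j\phi_j$. The genus zero Gromov--Witten invariants define an endomorphism $U_Y$ of $H^*(Y)\otimes R_Y$ by
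\begin{equation}\label{eqn:U}
\int_YU_Y(a)\cup b=\sum_{\beta\in\NE(Y)}\sum_{n\geq0}\langle E,a,b,s,\ldots,s\rangle_{0,n+3,\beta}\,\frac{x^\beta}{n!}.
\end{equation}
For an even class $\tau$, write $\tau=\tau_0+\tau_2+\tau_{\geq4}$ according to cohomological degree. By the string and divisor equations, quantum multiplication by the Euler field at $\tau$, with Novikov variables $Q^\beta$, is
\begin{equation}\label{eqn:euler}
\tau_0+U_Y\big|_{x^\beta=Q^\beta e^{\tau_2\cdot\beta},\ s=\tau_{\geq4}}.
\end{equation}

\begin{definition}
Let $\kk_Y$ be an algebraic closure of the fraction field of $R_Y$. The \defn{spectral class} $\spc(Y)$ is that of the formal connection
\[
\big(H^*(Y)\otimes\kk_Y[\![z]\!],\ \ z\partial_z-z^{-1}U_Y+\mu_Y\big).
\]
For a disconnected variety we sum over the components.
\end{definition}

\subsection{Minimal varieties}

\begin{proposition}\label{prop:minimal}
If $Y$ is minimal, then $\spc(Y)=\{\overline P_Y\}$.
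\end{proposition}

\begin{proof}
The moduli space in \eqref{eqn:U} has virtual dimension $d+c_1(Y)\cdot\beta+n$. Expand $E$ and $s$ into homogeneous classes. A term with insertions $e,a,b,\phi_{j_1},\ldots,\phi_{j_n}$ can be nonzero only if
\[
2d-\deg b=\deg a+\deg e+\sum_i(\deg\phi_{j_i}-2)-2c_1(Y)\cdot\beta.
\]
Here $\deg e\geq2$ and $c_1(Y)\cdot\beta\leq0$. So $U_Y$ raises cohomological degree by at least two, and Proposition~\ref{prop:triangular} applies.
\end{proof}

\subsection{Blowups}

Let $\iota\colon Z\subset X$ be smooth connected projective varieties, with $Z$ of codimension $r\geq2$ and normal bundle $\mathcal N$. Let $\pi\colon\tX\to X$ be the blowup along $Z$, with exceptional divisor $D$. Put
\[
Y_0=X,\qquad Y_1=\cdots=Y_{r-1}=Z.
\]
Let $\tau$ be the general even cohomology class of $\tX$, and consider the domain
\[
B=\CC\big[q^{\pm1/(2r-2)}\big][\![Q,\tau]\!].
\]
Here $Q$ stands for the Novikov variables of $X$, and $\deg q=2r-2$. The coordinate of $\tau$ along a class $\phi$ has degree $2-\deg\phi$, and $\deg Q^\beta=2c_1(X)\cdot\beta$. To a curve class $\beta$ on $\tX$, on $X$ or on $Z$ we attach, respectively, the monomial
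\[
m(\beta)=Q^{\pi_*\beta}q^{-D\cdot\beta},\qquad Q^\beta,\qquad Q^{\iota_*\beta}q^{-c_1(\mathcal N)\cdot\beta/(r-1)}.
\]

Let $Y$ be one of these three varieties, and let $\sigma\in H^{\mathrm{even}}(Y)\otimes B$ be homogeneous of total degree two, with $\sigma=\tau$ if $Y=\tX$. The substitution
\[
\rho_\sigma\colon R_Y\to B,\qquad x^\beta\mapsto m(\beta)e^{\sigma_2\cdot\beta},\quad s\mapsto\sigma_{\geq4}
\]
is well defined. The exponential makes sense because the coordinates of $\sigma_2$ have degree zero, so that their values at $Q=\tau=0$ are complex numbers. For $X$ and $Z$ the sums converge $Q$-adically. For $\tX$, homogeneity leaves finitely many contributions to each monomial in $Q$ and $\tau$. In accordance with \eqref{eqn:euler}, put
\[
\mathcal H(Y,\sigma)=\big(H^*(Y)\otimes B[\![z]\!],\ \ z\partial_z-z^{-1}(\sigma_0+\rho_\sigma(U_Y))+\mu_Y\big).
\]

\begin{theorem}[Iritani]\label{thm:iritani}
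There are elements $\sigma^{(j)}\in H^{\mathrm{even}}(Y_j)\otimes B$ for $0\leq j<r$, homogeneous of total degree two, such that
\begin{enumerate}
\item the Jacobian matrix of $(\sigma^{(0)},\ldots,\sigma^{(r-1)})$ with respect to $\tau$ is invertible over $B$,
\item there is a $B[\![z]\!]$-linear isomorphism $\mathcal H(\tX,\tau)\cong\bigoplus_j\mathcal H(Y_j,\sigma^{(j)})$ commuting with the connections.
\end{enumerate}
\end{theorem}

This is \cite[Theorems~1.1 and~5.18]{Iri}; see also \cite[\S2]{IriNotes}. We have kept only the $z$-direction of the connection, identified curve classes that differ by torsion, and set the odd coordinates to zero. The last step is harmless because the change of variables preserves parity.

\begin{proposition}\label{prop:blowup}
$\spc(\tX)=\spc(X)+(r-1)\spc(Z)$.
\end{proposition}

\begin{proof}
We first show that $\rho_\tau$ and each $\rho_j=\rho_{\sigma^{(j)}}$ are injective. A curve class on $\tX$ is determined by $\pi_*\beta$ and $D\cdot\beta$. So the monomials $m(\beta)$ are distinct in this case, and setting $\tau_2=0$ shows that $\rho_\tau$ is injective.

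Now let $f=\sum f_\beta(s)x^\beta\in R_{Y_j}$ be nonzero. Fix an ample class $\omega$ on $X$, and let $k$ be the least value of $\omega\cdot\beta$ with $f_\beta\neq0$. Let $\bar\sigma$ be the reduction of $\sigma^{(j)}$ modulo $Q$. The part of $\rho_j(f)$ of $\omega$-degree $k$ in $Q$ is the finite sum
\begin{equation}\label{eqn:leading}
\sum_{\omega\cdot\beta=k}m(\beta)\,f_\beta(\bar\sigma_{\geq4})\,e^{\bar\sigma_2\cdot\beta}.
\end{equation}
By Theorem~\ref{thm:iritani}(1), the coordinates of $\bar\sigma$, minus their constant terms, are part of a system of formal coordinates on the $\tau$-space. Distinct classes $\beta$ give distinct linear forms in $\bar\sigma_2$. Their exponentials are linearly independent over the polynomials in the remaining coordinates. Hence \eqref{eqn:leading} is nonzero.

Let $\Omega$ be an algebraic closure of the fraction field of $B$. By injectivity and Lemma~\ref{lem:formal}, after extending scalars to $\Omega$ the connections $\mathcal H(\tX,\tau)$ and $\mathcal H(Y_j,\sigma^{(j)})$ have spectral classes $\spc(\tX)$ and $\spc(Y_j)$. It remains to show that different summands have no eigenvalue in common.

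By Theorem~\ref{thm:iritani}(1) there is a $B$-linear combination $\partial_j$ of the partial derivatives in $\tau$ that sends $\sigma_0^{(j)}$ to $1$ and kills every other coordinate of $\sigma^{(0)},\ldots,\sigma^{(r-1)}$. It is $Q$-adically continuous and kills $Q$ and $q$, so it kills $\rho_i(R_{Y_i})$ for every $i$. Extend it to $\Omega$. An eigenvalue of the $i$th summand has the form $c=\sigma_0^{(i)}+c'$, where $c'$ is algebraic over $\rho_i(R_{Y_i})$. Therefore $\partial_jc=\delta_{ij}$, and $c$ determines $i$.
\end{proof}

\subsection{Projective bundles}

The next formula also follows from the work of Iritani and Koto \cite{IK}, but it is a formal consequence of the previous one.

\begin{lemma}\label{lem:bundle}
If $V$ is a vector bundle of rank $r\geq2$ on a smooth connected projective variety $Z$, then $\spc(\PP(V))=r\spc(Z)$.
\end{lemma}

\begin{proof}
Embed $Z$ in $\PP(V\oplus\cO)$ as the section with normal bundle $V$. In $X=\PP(V\oplus\cO)\times\PP^1$ consider $Z_1=Z\times\{0\}$ and $Z_2=Z\times\PP^1$, of codimensions $r+1$ and $r$.

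The blowup of the product of their ideals can be formed in two ways. We may blow up $Z_1$ and then the strict transform of $Z_2$, which is a copy of $Z_2$. Or we may blow up $Z_2$ and then the preimage of $Z_1$, which is a copy of $\PP(V)$ of codimension two. Proposition~\ref{prop:blowup} gives
\[
\spc(X)+r\spc(Z)+(r-1)\spc(Z_2)=\spc(X)+(r-1)\spc(Z_2)+\spc(\PP(V)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
By Bittner's theorem \cite[Theorem~3.1]{Bit}, the group $\KV$ is generated by smooth projective varieties subject to the relations $[\tX]-[D]=[X]-[Z]$. Proposition~\ref{prop:blowup} and Lemma~\ref{lem:bundle} show that $\spc$ respects them. For $Y$ smooth and projective we have $(\LL-1)[Y]=[Y\times\PP^1]-2[Y]$, which has spectral class zero. These elements span the ideal $(\LL-1)$. The value on minimal varieties is Proposition~\ref{prop:minimal}.
\end{proof}

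\section{Applications}

Throughout this section $\Kb=\KV/(\LL-1)$.

\subsection{A complex-valued measure}

We do not claim that $\spc$ is multiplicative, and we will not need it to be. Let $N\subset\Kb$ be the additive span of the classes of minimal varieties. A point is minimal, and so is a product of minimal varieties. Hence $N$ is a subring, and by the K\"unneth formula
\[
\spc\colon N\to\ZZ[\cP]
\]
is a ring homomorphism. The monoid $\cP$ embeds in the torsion-free group $\Gamma$ of quotients of its elements, so $\ZZ[\cP]$ is a domain. We grade it by giving $\{P\}$ the degree of the highest power of $y$ in $P$.

\begin{proposition}\label{prop:xi}
There is a ring homomorphism $\xi\colon\Kb\to\CC$ with the following property. If elements of $N$ have algebraically independent images under $\spc$, then they have algebraically independent images under $\xi$.
\end{proposition}

\begin{proof}
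The set $\{x\in N:\spc(x)\neq0\}$ is closed under multiplication, contains the nonzero integers, and does not contain $0$. Choose a prime ideal of $\Kb$ disjoint from it. Its residue field has characteristic zero and cardinality at most that of the continuum, so it embeds in $\CC$.
\end{proof}

\subsection{Hilbert schemes of points}

Let $S$ be a minimal surface. The Hilbert scheme $S^{[n]}$ is a smooth connected projective variety of dimension $2n$ \cite{Fog}, and $S^{[n]}\to\Sym^nS$ is crepant \cite{Bea}. The canonical class of $\Sym^nS$ pulls back to that of $S^n$, so it is nef. Hence $S^{[n]}$ is minimal.

\begin{lemma}\label{lem:hilb}
In $\Kb$, the difference $[\Sym^nS]-[S^{[n]}]$ is an integer combination of products $\prod_i[S^{[n_i]}]$ with $\sum_in_i<n$. In particular $[\Sym^nS]\in N$, and
\[
\spc(\Sym^nS)=\{\overline P_{S^{[n]}}\}+(\text{terms of degree}<2n).
\]
\end{lemma}

\begin{proof}
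G\"ottsche \cite{Got01} proved that in $\KV$,
\[
[S^{[n]}]=\sum_{a_1+2a_2+\cdots=n}\LL^{\,n-\sum a_i}\prod_i[\Sym^{a_i}S].
\]
Every term other than $[\Sym^nS]$ has $\sum a_i<n$. Set $\LL=1$ and use induction on $n$.
\end{proof}

\begin{example}
Writing $H_n=[S^{[n]}]$, the classes of $\Sym^2S$, $\Sym^3S$ and $\Sym^4S$ in $\Kb$ are
\[
H_2-H_1,\qquad H_3-H_1^2-H_1,\qquad H_4-H_2H_1-H_2.
\]
\end{example}

\begin{lemma}\label{lem:independent}
Let $I$ be the set of positive integers if $b_1(S)>0$, and the set of positive even integers otherwise. Then the elements $\overline P_{S^{[n]}}$ with $n\in I$ are multiplicatively independent.
\end{lemma}

\begin{proof}
It suffices to prove this for $P_n=P_{S^{[n]}}$. With $b_i=b_i(S)$, G\"ottsche's formula \cite{Got90} reads
\[
\sum_{n\geq0}P_nt^n=\prod_{k\geq1}\prod_{i=0}^4\big(1-(-1)^iy^{2k-2+i}t^k\big)^{(-1)^{i+1}b_i}.
\]
Omitting the factor $(k,i)=(1,0)$ gives the series $\sum(P_n-P_{n-1})t^n$, which has nonnegative coefficients. In each remaining factor the exponent of $y$ is at least that of $t$, with equality only for $(k,i)=(1,1)$ and $(2,0)$. Therefore
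\[
P_n-P_{n-1}=c_ny^n+O(y^{n+1}),\qquad\text{where}\qquad\sum_{n\geq0}c_nt^n=\frac{(1+t)^{b_1}}{1-t^2}.
\]
If $b_1>0$, every $c_n$ is positive. If $b_1=0$, then $c_n$ is $1$ for even $n$ and $0$ for odd $n$.

In both cases, if $n'$ is the predecessor of $n\in I$ in $I\cup\{0\}$, then $P_n-P_{n'}$ vanishes to order exactly $n$ at $y=0$. Since $P_{n'}(0)=1$, so does $\log(P_n/P_{n'})$. Power series with distinct orders of vanishing are linearly independent, and $P_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
Take $\xi$ from Proposition~\ref{prop:xi}. If $S$ is not ruled, it is obtained from a minimal surface $S_0$ by blowing up $m\geq0$ points. Then $[S]=[S_0]+m\LL$, so in $\Kb[\![t]\!]$ we have
\[
Z_S(t)=Z_{S_0}(t)(1-t)^{-m}.
\]
By Lemma~\ref{lem:hilb}, $[\Sym^nS]$ lies in $N$, and the part of highest degree of its spectral class is $\{\overline P_{S_0^{[n]}}\}$. By Lemma~\ref{lem:independent} these leading parts are algebraically independent for $n\in I$. The spectral classes themselves are then algebraically independent, and Proposition~\ref{prop:xi} finishes the proof.
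\end{proof}

\subsection{The rationality criterion}

Recall that $[X]\mapsto Z_X(t)$ extends to a group homomorphism $\sigma_t$ from $\KV$ to $1+t\KV[\![t]\!]$, and that $\sigma_t(\LL x)=\sigma_{\LL t}(x)$ \cite[Lemma~4.4]{Got01}.

\begin{theorem}\label{thm:general}
Let $X$ be a variety whose class in $\KV$ has the form
\[
[X]=\sum_{i=1}^kf_i(\LL)[S_i]+x.
\]
Here the $S_i$ are minimal surfaces, the $f_i$ are integer polynomials with $f_i(1)>0$, and $x$ is a $\ZZ[\LL]$-linear combination of classes of points and smooth projective curves. If $k=0$, then $Z_X$ is rational over $\KV$. If $k>0$, then $\xi(Z_X)$ is transcendental over $\CC(t)$.
\end{theorem}

\begin{proof}
For a smooth connected projective curve $C$, the series $(1-t)(1-\LL t)Z_C(t)$ is a polynomial \cite{Kap}. So $\sigma_t(x)$ is a quotient of polynomials with constant term $1$. This settles the case $k=0$.

Let $k>0$. Up to a nonzero rational factor, $\xi(Z_X)$ is the image under $\xi$ of
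\[
\prod_iZ_{S_i}(t)^{f_i(1)}=\sum_na_nt^n\in N[\![t]\!].
\]
By Lemma~\ref{lem:hilb}, the part of degree $2n$ of $\spc(a_n)$ is a sum of basis elements with positive coefficients, and $\{\overline P_{S_1^{[n]}}\}$ is one of them.

Take finitely many of the $\spc(a_n)$, and let $\Gamma'\subset\Gamma$ be the finitely generated subgroup generated by their supports. By Lemma~\ref{lem:independent} there are an $n$ and a homomorphism $v\colon\Gamma\to\QQ$ that vanishes on $\Gamma'$ but not on $\overline P_{S_1^{[n]}}$. In the grading of $\ZZ[\Gamma]$ defined by $v$, the element $\spc(a_n)$ has a term of nonzero degree. It is therefore transcendental over $\ZZ[\Gamma']$. By induction, infinitely many of the $\spc(a_n)$ are algebraically independent, and the same is true of the $\xi(a_n)$.

On the other hand, suppose that a power series is algebraic over $\CC(t)$. By the Newton--Puiseux theorem, its coefficients are algebraic over the field generated by the finitely many coefficients of its equation. So $\sum\xi(a_n)t^n$ is transcendental.
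\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
A ruled surface has class $(1+\LL)[C]+m\LL$ with $m\in\ZZ$, so (1) implies (2). Clearly (2) implies (3) and (3) implies (4). A surface that is not ruled has class $[S_0]+m\LL$ with $S_0$ minimal, and $\xi$ factors through $\Kb$. So (4) implies (1) by Theorem~\ref{thm:general}.
\end{proof}

\begin{corollary}\label{cor:others}\,
\begin{enumerate}
\item Let $X$ be any quasi-projective variety of dimension two. Then $Z_X$ is rational over $\KV[\LL^{-1}]$ if and only if every two-dimensional component of $X$ is ruled.
\item Let $X$ be a smooth projective threefold birational to $S\times\PP^1$. Then $Z_X$ is rational over $\KV[\LL^{-1}]$ if and only if $S$ is ruled.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), $[X]$ differs from the sum of smooth projective models of its two-dimensional components by curves and points. In (2), we may take $S$ smooth and projective. Weak factorization \cite{AKMW} shows that $[X]-(1+\LL)[S]$ is a $\ZZ[\LL]$-linear combination of curves and points. Apply Theorem~\ref{thm:general}.
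\end{proof}

\section{Motivic measures commuting with symmetric products}

We now prove Theorem~\ref{thm:binomial}. The idea is to record a variety of general type as a quotient of a product, and to take the P\'olya cycle index of the group that acts on the factors.

\subsection{Canonical models}

A \defn{canonical model} is a normal projective variety with canonical singularities and ample canonical class. A point is allowed. Every variety of general type is birational to exactly one canonical model \cite{BCHM}. A product is a canonical model if and only if its factors are.

Let $\cI$ be the set of isomorphism classes of canonical models $W$ of positive dimension such that the smooth locus $W_\reg$ is simply connected and $W$ is not a product of two varieties of positive dimension. The next lemma is standard (cf.~\cite{BHPS}).

\begin{lemma}\label{lem:factors}
A canonical model $W$ with simply connected smooth locus is a product of members of $\cI$. The projections onto the factors are unique up to order and isomorphism.
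\end{lemma}

\begin{proof}
Existence follows by induction on dimension. Let $W=\prod W_i=\prod W_j'$ be two decompositions. Each $W_i$ has rational singularities and a simply connected resolution, so $H^1(W_i,\cO)=0$. Hence every line bundle on $W$ is an exterior product of line bundles $L_i$ on the $W_i$.

Apply this to the pullback of an ample bundle from $W_j'$. The $L_i$ are then semiample, and comparing section rings shows that $W\to W_j'$ is the product of the contractions they define. Since $W_j'$ is indecomposable, all but one of these contractions map to a point. So $W\to W_j'$ factors through some $W\to W_i$. By symmetry the latter factors through some $W\to W'_{j'}$. This forces $j'=j$, and the two maps between $W_i$ and $W_j'$ are mutually inverse.
\end{proof}

We use the following fact from \cite[Proposition~1]{AA}: if $Y$ is smooth of dimension at least two, then $\Sym^nY$ has canonical singularities. In dimension at least two the map $W^n\to\Sym^nW$ is \'etale in codimension one, so it pulls back the canonical class to the canonical class.

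\begin{lemma}\label{lem:symcan}
If $W$ is a canonical model of dimension at least two, then so is $\Sym^nW$.
\end{lemma}

\begin{proof}
The canonical class of $\Sym^nW$ is $\QQ$-Cartier and ample because that of $W^n$ is. Let $Y\to W$ be a resolution. The relative canonical divisor of $\Sym^nY\to\Sym^nW$ pulls back to that of $Y^n\to W^n$, so it is effective. As $\Sym^nY$ has canonical singularities, so does $\Sym^nW$.
\end{proof}

\subsection{The cycle index}

Let $\Lambda_\cI$ be the tensor product of copies of the ring of symmetric functions indexed by $\cI$. It is the free special $\lambda$-ring on $\cI$. Write $p_k^{(i)}$ for the power sums in the $i$th copy, so that the Adams operations are $\psi_kp_m^{(i)}=p_{km}^{(i)}$.

Let $W$ be a canonical model such that $G=\pi_1(W_\reg)$ is finite. Let $\widehat W$ be the normalization of $W$ in the universal cover of $W_\reg$. The map $\widehat W\to W$ is finite and \'etale in codimension one, so $\widehat W$ is a canonical model \cite[Proposition~5.20]{KM}. Its smooth locus is simply connected. By Lemma~\ref{lem:factors}, $G$ permutes the factors of $\widehat W$. The factors in a cycle $\gamma$ of an element of $G$ all belong to one class $i(\gamma)\in\cI$.

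\begin{definition}
The \defn{cycle index} of $W$ is
\[
\cyc(W)=\frac1{|G|}\sum_{g\in G}\ \prod_{\text{cycles $\gamma$ of $g$}}p_{|\gamma|}^{(i(\gamma))}.
\]
If $\pi_1(W_\reg)$ is infinite we put $\cyc(W)=0$.
\end{definition}

This is the Frobenius characteristic of a permutation representation of a product of symmetric groups \cite[Ch.~I, \S7]{Mac}, so it lies in $\Lambda_\cI$. The cycle index of a point is $1$.

\begin{proposition}\label{prop:cyc}
For canonical models $W$ and $W'$ we have $\cyc(W\times W')=\cyc(W)\cyc(W')$. If $\dim W\geq2$, then $\cyc(\Sym^nW)=\sigma_n(\cyc(W))$.
\end{proposition}

\begin{proof}
The first claim holds because $(W\times W')_\reg=W_\reg\times W'_\reg$.

For the second, let $G=\pi_1(W_\reg)$ and $n\geq1$. The configuration space of $n$ distinct unordered points of $W_\reg$ is open in $(\Sym^nW)_\reg$, with complement of codimension at least two. The diagonals of $W_\reg^n$ also have codimension at least two. It follows that $\pi_1((\Sym^nW)_\reg)=G\wr\Sigma_n$. If $G$ is infinite, both sides of the formula vanish.

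If $G$ is finite, the cover attached to $\Sym^nW$ is $\widehat W^n$. Consider an element $(g_1,\ldots,g_n;w)$ of $G\wr\Sigma_n$. A cycle of $w$ of length $k$ has a cycle product $g\in G$, and each cycle of $g$ of length $m$ on the factors of $\widehat W$ gives a cycle of length $km$ on the factors of $\widehat W^n$. For fixed $w$ the cycle products are independent and uniformly distributed in $G$. Hence
\[
\cyc(\Sym^nW)=\frac1{n!}\sum_{w\in\Sigma_n}\ \prod_{\text{cycles $\gamma$ of $w$}}\psi_{|\gamma|}(\cyc(W))=\sigma_n(\cyc(W)).\qedhere
\]
\end{proof}

\subsection{The ring of characteristic cycles}

Every smooth connected projective variety $Y$ has a dominant rational map to a variety $B$ that is not uniruled, with rationally connected general fibre \cite[IV.5]{Kol}, \cite{GHS}. These properties determine $B$ up to birational equivalence, and we call it the \defn{rational quotient} of $Y$. Put
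\[
\varphi(Y)=
\begin{cases}
\cyc(W)&\text{if $B$ is of general type, with canonical model $W$,}\\
0&\text{otherwise.}
\end{cases}
\]

\begin{theorem}\label{thm:phi}
The function $\varphi$ extends to a surjective $\lambda$-ring homomorphism $\KV\to\Lambda_\cI$ with $\varphi(\LL)=0$.
\end{theorem}

\begin{proof}
The rational quotient is a stable birational invariant and commutes with products. A product is of general type if and only if both factors are. So $\varphi$ is a multiplicative stable birational invariant by Proposition~\ref{prop:cyc}. By \cite{LL03} it extends to a ring homomorphism that kills $\LL$.

Since $\sigma_t$ turns sums into products, it is enough to prove $\varphi(\Sym^nY)=\sigma_n(\varphi(Y))$ for $n\geq1$ and $Y$ smooth, connected and projective. Let $Y_n$ be a projective resolution of $\Sym^nY$. Shein \cite[Theorem~1.4]{Shein} proved that $[Y_n]\equiv[\Sym^nY]$ modulo $\LL$, so we may compute with $Y_n$. Let $B$ be a smooth projective model of the rational quotient of $Y$. The general fibre of $Y_n\dashrightarrow\Sym^nB$ is rationally connected.

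If $B$ is a point, then $Y_n$ is rationally connected, and both sides equal $1$.

If $B$ is a curve, it has positive genus, so $\varphi(Y)=0$. There is a nonconstant map from $Y_n$ to the Jacobian of $B$, and it factors through the rational quotient of $Y_n$. A smooth projective model of that quotient therefore has infinite fundamental group. If it has a canonical model $W$, then $\pi_1(W_\reg)$ surjects onto this group. Hence $\varphi(Y_n)=0$.

If $\dim B\geq2$, the canonical class of $B$ is pseudoeffective \cite{BDPP}. So is that of $\Sym^nB$, and it is big if and only if that of $B$ is. Since $\Sym^nB$ has canonical singularities, it is not uniruled, and it is of general type if and only if $B$ is. Thus it is the rational quotient of $Y_n$. If $B$ is not of general type, both sides vanish. Otherwise the formula follows from Lemma~\ref{lem:symcan} and Proposition~\ref{prop:cyc}.

Finally, a resolution of a member $i$ of $\cI$ is sent to $p_1^{(i)}$, and these elements generate $\Lambda_\cI$ as a $\lambda$-ring.
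\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binomial}]
The surfaces $\mathcal U_d$ are simply connected and have ample canonical class, so they are not products of curves. They are pairwise non-isomorphic because their canonical classes have different self-intersections. So they are distinct members of $\cI$. Compose $\varphi$ with the $\lambda$-ring homomorphism $\Lambda_\cI\to\PS$ that sends the generator indexed by $\mathcal U_d$ to $M_d$ and all other generators to zero. This proves (1).

For (2), write $X$ as a product of $m\geq1$ members of $\cI$. Then $\varphi(X)$ is a product of $m$ generators. Regard $\QQ$ as a binomial ring, and compose $\varphi$ with the $\lambda$-ring homomorphism $\Lambda_\cI\to\QQ$ sending every generator to $\frac12$. A $\lambda$-ring homomorphism from $\KV$ to a binomial ring factors through $\RC$. This one sends $[X]$ to $2^{-m}$, and so it sends $Z_X(t)$ to
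\[
(1-t)^{-1/2^m},
\]
which is not a rational function.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKMW}
D.~Abramovich, K.~Karu, K.~Matsuki, and J.~W{\l}odarczyk.
Torification and factorization of birational maps.
{\em J. Amer. Math. Soc.}, 15:531--572, 2002.

\bibitem{AA}
D.~Arapura and S.~Archava.
Kodaira dimension of symmetric powers.
{\em Proc. Amer. Math. Soc.}, 131:1369--1372, 2003.

\bibitem{Bea}
A.~Beauville.
Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle.
{\em J. Differential Geom.}, 18:755--782, 1983.

\bibitem{BHPS}
B.~Bhatt, W.~Ho, Z.~Patakfalvi, and C.~Schnell.
Moduli of products of stable varieties.
{\em Compos. Math.}, 149:2036--2070, 2013.

\bibitem{BCHM}
C.~Birkar, P.~Cascini, C.~D. Hacon, and J.~McKernan.
Existence of minimal models for varieties of log general type.
{\em J. Amer. Math. Soc.}, 23:405--468, 2010.

\bibitem{Bit}
F.~Bittner.
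The universal Euler characteristic for varieties of characteristic zero.
{\em Compos. Math.}, 140:1011--1032, 2004.

\bibitem{BDPP}
S.~Boucksom, J.-P. Demailly, M.~P\u{a}un, and T.~Peternell.
The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension.
{\em J. Algebraic Geom.}, 22:201--248, 2013.

\bibitem{CKK}
L.~F. Cavenaghi, L.~Katzarkov, and M.~Kontsevich.
$9\frac12$ lectures in atom theory.
arXiv:2612.15096, 2026.

\bibitem{DL}
J.~Denef and F.~Loeser.
On some rational generating series occurring in arithmetic geometry.
In {\em Geometric aspects of Dwork theory}, pages 509--526. de Gruyter, 2004.

\bibitem{Fog}
J.~Fogarty.
Algebraic families on an algebraic surface.
{\em Amer. J. Math.}, 90:511--521, 1968.

\bibitem{GO}
A.~G and A.~O'Desky.
Polysymmetric functions and motivic measures of configuration spaces.
arXiv preprint, 2022.

\bibitem{Got90}
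L.~G\"ottsche.
The Betti numbers of the Hilbert scheme of points on a smooth projective surface.
{\em Math. Ann.}, 286:193--207, 1990.

\bibitem{Got01}
L.~G\"ottsche.
On the motive of the Hilbert scheme of points on a surface.
{\em Math. Res. Lett.}, 8:613--627, 2001.

\bibitem{GHS}
T.~Graber, J.~Harris, and J.~Starr.
Families of rationally connected varieties.
{\em J. Amer. Math. Soc.}, 16:57--67, 2003.

\bibitem{Iri}
H.~Iritani.
Quantum cohomology of blowups.
arXiv:2307.13555.

\bibitem{IriNotes}
H.~Iritani.
Notes on the decomposition theorem for blowups.
arXiv:2604.10028, 2026.

\bibitem{IK}
H.~Iritani and Y.~Koto.
Quantum cohomology of projective bundles.
arXiv:2307.03696.

\bibitem{Kap}
M.~Kapranov.
The elliptic curve in the S-duality theory and Eisenstein series for Kac--Moody groups.
arXiv:math/0001005, 2000.

\bibitem{KKPY}
L.~Katzarkov, M.~Kontsevich, T.~Pantev, and T.~Y. Yu.
Birational invariants from Hodge structures and quantum multiplication.
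arXiv:2508.05105, 2025.

\bibitem{Kol}
J.~Koll\'ar.
{\em Rational curves on algebraic varieties}.
Springer, 1996.

\bibitem{KM}
J.~Koll\'ar and S.~Mori.
{\em Birational geometry of algebraic varieties}.
Cambridge University Press, 1998.

\bibitem{KS}
M.~Kontsevich and S.~Szab\'o.
Moduli of atoms of complex projective varieties.
arXiv:2607.22074, 2026.

\bibitem{LL03}
M.~Larsen and V.~A. Lunts.
Motivic measures and stable birational geometry.
{\em Mosc. Math. J.}, 3:85--95, 2003.

\bibitem{LL04}
M.~Larsen and V.~A. Lunts.
Rationality criteria for motivic zeta functions.
{\em Compos. Math.}, 140:1537--1560, 2004.

\bibitem{LL20}
M.~Larsen and V.~A. Lunts.
Irrationality of motivic zeta functions.
{\em Duke Math. J.}, 169:1--30, 2020.

\bibitem{Mac}
I.~G. Macdonald.
{\em Symmetric functions and Hall polynomials}.
Oxford University Press, second edition, 1995.

\bibitem{Sab}
C.~Sabbah.
{\em Isomonodromic deformations and Frobenius manifolds}.
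Springer, 2007.

\bibitem{Shein}
V.~Shein.
Singularities of symmetric powers and irrationality of motivic zeta functions.
arXiv:2508.15065, 2025.

\end{thebibliography}

\end{document}
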